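\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bd}{\partial}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newtheorem{df}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\title{Closed orientable generalized 3-manifolds are resolvable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every closed orientable ENR homology 3-manifold is shown to be a cell-like image of a closed 3-manifold. This settles the three-dimensional resolution conjecture in the closed orientable case.
\end{abstract}

\noindent{\em MSC} (2020): 57P05, 57N60, 57K30, 57P10.

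\noindent{\em Keywords and phrases}: generalized 3-manifold, resolution, locally indicable group, Poincar\'e duality pair, controlled homotopy equivalence.

\section{Introduction}

Our point of departure is the following result of \cite{FT}, which extends an earlier one of Po\'enaru.

\begin{theo}[Funar--Thickstun]
If an open 3-manifold has the proper homotopy type of a geometrically simply connected polyhedron, then it is simply connected at infinity.
\end{theo}

The reason is that a 3-manifold inherits connectivity from a space which maps to it with non-zero degree. At small scales, instead of at infinity, this principle bears on the problem of recognizing 3-manifolds by their local homotopy theory.

A {\em generalized $n$-manifold} is a Euclidean neighborhood retract $X$ with the local homology groups of $\mathbf R^n$. A {\em resolution} of $X$ is a proper surjection from an $n$-manifold onto $X$ which is {\em cell-like}: each point inverse is null-homotopic in each of its neighborhoods. Cannon's resolution conjecture \cite{Ca} asserts that resolutions exist. For $n\ge4$ there is a single obstruction \cite{Qu}, which need not vanish when $n\geq 6$ \cite{BFMW}.

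For $n=3$ the conjecture implies the Poincar\'e conjecture, and it remained open after Perelman's work; see the survey \cite{CRT}. Granted the Poincar\'e conjecture, Thickstun proved it when the set of non-manifold points has dimension zero \cite{T1} or general position dimension one \cite{T2}. Daverman and Thickstun proved it under a simplicial approximation hypothesis \cite{DT}. We need no hypothesis on the singularities.

\begin{theo}\label{main}
Every closed orientable generalized 3-manifold has a resolution.
\end{theo}

\begin{rem}{\rm
By \cite{DR}, a resolvable generalized 3-manifold is a manifold if and only if it has the spherical simplicial approximation property. For closed orientable spaces the word ``resolvable'' can now be dropped. We do not treat non-compact or non-orientable spaces.}
\end{rem}

\noindent{\bf Provisos}: $X$ is a compact connected oriented generalized 3-manifold with a fixed metric. Manifolds are orientable and PL. We use freely the Poincar\'e conjecture \cite{MT}, the residual finiteness of 3-manifold groups, and the classical theory in \cite{He,Ja,Wa}.

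\medskip
\noindent{\bf Earlier ideas}: Section 3 carries out, for a class of groups, the hierarchy program described by Kapovich and Kleiner \cite{KK}. Lemma \ref{atoms} is a version of their theorem, and the finiteness it needs comes from Jaikin-Zapirain and Linton \cite{JL}. Enlarging a subgroup at constant rank is modeled on Stallings folds and Po\'enaru's zipping. Algebraic loop theorems are due to Thomas and to Crisp \cite{Cr}, and the termination argument follows Haken and Jaco \cite{Ja}. The covering trick in Section 4 goes back to Simon. Surfaces of least genus in wild two-ended open sets were used by Pardon \cite{Pa}. When $X$ is a manifold, Proposition \ref{rigid} is Jakobsche's theorem \cite{Jk}.

\section{Statement of results}

\begin{df}{\rm
A group is {\em locally indicable} if each non-trivial finitely generated subgroup maps onto $\Z$. It is {\em good} if moreover it has cohomological dimension at most $2$ and vanishing second $L^2$-Betti number. A {\em target} is a connected aspherical complex with locally indicable fundamental group.

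A {\em good pair} $(B,S)$ consists of a target $B$ with good group, a non-empty closed oriented surface $S\subset B$, and a class $[B]\in H_3(B,S)$ with boundary $[S]$, such that $\cap[B]:H^i(B,S;L)\to H_{3-i}(B;L)$ is bijective for every local system $L$.}
\end{df}

\begin{df}{\rm
A {\em system} is a finite family $\cZ$ of disjoint continua of dimension at most one in $X$. Given disjoint open neighborhoods $U_Z$ of its members, a {\em model} consists of a closed connected 3-manifold $M$, a degree one map $g:X\to M$, and disjoint compact connected 3-submanifolds $W_Z$, with these properties.
\begin{enumerate}
\item[(M1)] $g(Z)\subset W_Z$ and $g^{-1}(W_Z)\subset U_Z$.
\item[(M2)] If $\cZ'\subset\cZ$ and $f$ maps $X-\bigcup\cZ'$ to a target, there is a map $f'$ defined on $M-W(\cZ')$ with $f'g\simeq f$ on $X-\bigcup_{Z\in\cZ'}U_Z$. Here $W(\cZ')=\bigcup_{Z\in\cZ'}W_Z$.
\item[(M3)] A lift of $g|U_Z$ to a covering of $M-W(\cZ-\{Z\})$ meets only one component of the preimage of $W_Z$.
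\end{enumerate}}
\end{df}

\begin{df}{\rm
A map $h:M\to X$ from a closed 3-manifold is an {\em $\eta$-equivalence} if it has a homotopy inverse $k$ such that the tracks of both homotopies, measured in $X$, have diameter less than $\eta$.}
\end{df}

\begin{rem}\label{facts}{\rm
We record some standard facts. The space $X$ has dimension $3$, and its open subsets and their coverings satisfy Poincar\'e and Alexander duality.
\begin{enumerate}
\item There are finite 3-complexes $P$ and maps $p:X\to P$, $q:P\to X$ such that the images of the simplices, and the tracks of a homotopy $qp\simeq id$, are as small as we wish. We call such a $P$ {\em fine}.
\item A closed set of dimension at most one separates no connected open set. So paths can be pushed off it, and made finite unions of arcs, by small homotopies. A compact set of dimension at most one in a connected open set lies in a continuum of dimension at most one there: add a null sequence of arcs.
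\item Every non-empty open set contains a {\em clasp}: disjoint loops $\alpha,\beta$, each a finite union of arcs and null-homotopic in that set, with linking number one there. Take a tiny simple closed curve for $\alpha$ and use Alexander duality.
\item (Eilenberg--Borsuk \cite{Bo}.) A map from a closed set $A\subset X$ to a connected complex extends over $X-Z$, for some compact $Z\subset X-A$ of dimension at most one.
\end{enumerate}}
\end{rem}

The theorem rests on four propositions. The first gives the second, which gives the third.

\begin{prop}\label{real}
Every good pair $(B,S)$ is homotopy equivalent rel $S$ to a compact 3-manifold with boundary $S$.
\end{prop}

\begin{prop}\label{model}
Every non-empty system has a model, for any choice of the $U_Z$.
\end{prop}

\begin{prop}\label{approx}
For every $\eta>0$ there is an $\eta$-equivalence $M\to X$.
\end{prop}

\begin{prop}\label{rigid}
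For every $\epsilon>0$ there is $\eta>0$ such that, for any $\eta$-equivalences $h:M\to X$ and $h':M'\to X$, some homeomorphism $\psi:M\to M'$ satisfies $d(h'\psi,h)<\epsilon$.
\end{prop}

\noindent{\it Proof of Theorem \ref{main} from the Propositions:}
The last two propositions give a single $M$ and $\eta_n$-equivalences $h_n:M\to X$ with $\eta_n\to0$ and $d(h_n,h_{n+1})<2^{-n}$. They converge to a surjection $f$. Given a neighborhood $U$ of $x$, choose neighborhoods $U''\subset U'$ of $x$ with $\overline{U'}\subset U$ and $\overline{U''}$ null-homotopic in $U'$. For large $n$, the set $f^{-1}(x)$ lies in $h_n^{-1}(U'')$, which is null-homotopic in $h_n^{-1}(U')\subset f^{-1}(U)$. $\Box$

\section{Proof of Proposition 2.1}

For a locally indicable group $\Gamma$, the ring $\Q\Gamma$ lies in a division ring $D$ of affiliated operators, and $\dim_DH_i(Q;D)$ is the $i$-th $L^2$-Betti number of any subgroup $Q$ \cite{JLA}. Subgroups of good groups are good, and finitely generated good groups are of type $FP$ \cite{JL}. For such a group $Q\neq1$ put
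$$b(Q)=\dim_DH_1(Q;D)=-\chi(Q).$$

Let $\Gamma$ be good. A {\em dual complex} for $\Gamma$ is an infinite connected locally finite complex $K$ with a connected $\Gamma$-covering $Y$, such that $H_1(Y)=0$ and $H^1_c(K;L)\cong H_2(\Gamma;L)$ naturally in the $\Gamma$-module $L$. Fix one.

For $T\subset\Gamma$, a set of cells or of group elements is {\em $T$-finite} if it lies in $TE$ for a finite set $E$. A {\em $T$-cut} is a function from the vertices of $Y$ to an abelian group $J$ whose coboundary has $T$-finite support. Let $\Cut(T)$ be the group of $T$-cuts, modulo constants and functions with $T$-finite support. Let $\cF_T$ be the module of functions $\Gamma\to J$ with $T$-finite support. Then
$$\Cut(T)=H^1_c(K;\cF_T)=H_2(\Gamma;\cF_T).$$
For a finitely generated subgroup $Q$, Shapiro's lemma gives
\begin{equation}\label{cut}
\Cut(Q)=H_2(Q;J^Q)=\mathrm{Hom}(H^2(Q;\Z Q),J).
\end{equation}

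\begin{lemma}\label{atoms}
For finitely generated $Q$ there is a connected, $Q$-invariant, $Q$-finite subcomplex $A\subset Y$ such that no component of $Y-A$ is $Q$-finite, and every $Q$-cut is equivalent to one which is constant on these components. If $Q$ is one-ended, their stabilizers are closed surface groups which make $Q$ an orientable $PD_3$ pair.
\end{lemma}
\pf In (\ref{cut}) take $J=H^2(Q;\Z Q)$ and a cut representing the identity. Choose $A$ to contain its coboundary, and add to $A$ the $Q$-finite components of the complement. Let $\Omega$ be the set of remaining components. By naturality $\Cut(Q)=J^\Omega/J$ for every $J$. Hence $H^2(Q;\Z Q)=\ker(\Z\Omega\to\Z)$.

If $Q$ is one-ended, it is a duality group with this dualizing module. So $(Q,\Omega)$ is a $PD_3$ pair and the stabilizers are $PD_2$ groups \cite{BE}, hence surface groups \cite{EL}. $\Box$

\medskip
These components, which are well defined up to $Q$-finite sets, are the {\em atoms} of $Q$.

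A {\em half-space} is a set $C$ of vertices, invariant under a closed surface group $R\le\Gamma$, whose indicator function is non-zero in $\Cut(R)$. By (\ref{cut}) it then spans $\Cut(R)$ when $J=\Q$. Summing the coboundaries of the $gC$ over $\Gamma/R$ gives a class $[C]\in H^1_c(K;\Z)$, which corresponds to $\pm[R]$. Any $Q$-invariant integral $Q$-cut has a class in the same way, and it is a combination of the classes of the atoms of $Q$.

Two sets of vertices {\em cross} if none of their four corners is $\Gamma$-finite. Complementary components of two disjoint connected subcomplexes never cross.

\begin{lemma}\label{zip}
Let $Q$ be finitely generated and $Q'=\langle Q,g\rangle$. Suppose that $C$ crosses $gC'$, where $C,C'$ are half-spaces whose groups $R,R'$ lie in $Q$. Then $b(Q')\le b(Q)$, and $Q'$ is one-ended if $Q$ is. If $b(Q')=b(Q)$, any two atoms of $Q'$ are distinguished by a $Q'$-translate of a $Q$-cut.
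\end{lemma}
\pf Take $J=\Q$. For subgroups $R,R'$ one has $\cF_R\cap\cF_{gR'}=\cF_{R\cap gR'g^{-1}}$, whence an exact sequence
$$\Cut(R)\oplus\Cut(gR')\to\Cut(R\cup gR')\stackrel{\bd}{\to}H_1(\Gamma;\cF_{R\cap gR'g^{-1}}).$$
Let $u$ be the indicator of $C\cap gC'$. Because of the crossing, $u$ is not equivalent to a combination of the indicators of $C$ and $gC'$. So $\bd u\ne0$ and $R\cap gR'g^{-1}\neq1$.

Thus $E=Q\cap gQg^{-1}$ is non-trivial. If $Q$ is one-ended, then in any free splitting of $Q'$ the groups $Q$ and $gQg^{-1}$ fix one and the same unique vertex, so $Q'$ fixes it. Hence $Q'$ is one-ended.

Choose $1\ne c\in E$, a generator if $E$ is cyclic. Let $\pi\to Q'$ be the surjection from the HNN extension of $Q$ over $\langle c\rangle$ with stable letter $g$. Since $H_*(\langle c\rangle;D)=0$, we have $H_*(\pi,Q;D)=0$. So $H_1(Q;D)\to H_1(Q';D)$ is onto, and $b(Q')\le b(Q)$.

Suppose equality holds. Then $(Q',Q)$ and $(Q',\pi)$ are $D$-acyclic. So $D\otimes H_2(Q',\pi;\Z Q')=0$, and therefore $H^2(Q',\pi;\Q Q')=0$. It follows that
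\begin{equation}\label{inj}
H^2(Q',Q;\Q Q')\to H^2(\pi,Q;\Q Q')=H^1(\langle c\rangle;\Q Q')
\end{equation}
is injective. By (\ref{cut}), the difference of two atoms is a non-zero element of $H^2(Q';\Q Q')$. If no translate of a $Q$-cut distinguishes them, it lifts to $\xi\in H^2(Q',Q;\Q Q')$. We show that (\ref{inj}) kills $\xi$, which is a contradiction.

Using the HNN extension over $E$, we see that the image of $\xi$ is the restriction of a class $\zeta\in H^1(E;\Q Q')$ which vanishes in $H^1(E;D)$. There are three cases.

Suppose $c$ lies in a finitely generated non-cyclic $E_0\le E$. If $E_0$ is one-ended then $\zeta|E_0=0$. Otherwise $E_0$ is non-amenable by Stallings' theorem, and its Laplacian is invertible in the von Neumann algebra. Writing $\zeta(x)=(x-1)d$ with $d\in D$, we get $d\in\ell^2\Gamma$. An $\ell^2$ function with finitely supported coboundary has finite support, so again $\zeta|E_0=0$.

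Suppose $E$ is locally cyclic but not cyclic. Then $\zeta|\langle c\rangle$ is a finitely supported $E$-invariant function on $\langle c\rangle\backslash Q'$, so it is zero.

Suppose $E=\langle c\rangle$. Then $R\cap gR'g^{-1}$ has finite index in $E$, so $\bd u$ generates $H_1(E;\Q^E)$. By naturality of Mayer--Vietoris sequences, $\langle\zeta,\bd u\rangle=\pm\langle\xi,u\rangle$. This is zero, because $u$ is a product of two cuts which do not distinguish the atoms. So the coordinate of $\zeta$ at the coset $E$ vanishes. The translates of $u$ dispose of the other cosets. $\Box$

\medskip
Given a half-space $C$, take a finite subcomplex of $K$ containing the image of its coboundary and having only infinite complementary components. The components of the preimage of the complement are the {\em far pieces}.

\begin{lemma}\label{tree}
Suppose that $C$ crosses none of its translates and $[C]\ne0$. Then $\Gamma$ acts without inversion on a tree, with one orbit of edges and closed surface groups as edge stabilizers. The far pieces map equivariantly to vertices. On a path joining two far pieces, $[C]$ is a fixed non-zero multiple of the signed distance in the tree.
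\end{lemma}
\pf The translates of $C$ induce nested bipartitions of the set of far pieces, and only finitely many translates separate two given pieces. Take the dual tree. The stabilizer of a bipartition is torsion-free and contains a conjugate of $R$ with finite index, so it is a surface group. An inversion would force $[C]=0$. $\Box$

\medskip
A good pair $(B,S)$ with group $G$ has a dual complex. Indeed, duality makes $G$ of type $FP$. So there is a finite 2-complex $K_0\supset S$ mapping to $B$ whose $G$-covering is connected and has $H_1=0$. Put $K=K_0\cup S\times[0,\infty)$. The far pieces correspond to the components of the preimage $\widetilde S$ of $S$ in the universal covering $\widetilde B$.

\begin{lemma}\label{periodic}
Let $(B,S)$ be a good pair with group $G$ and $\pi_1$-injective boundary of positive genus. Let $\varphi:G\to\Z$ be onto and trivial on the boundary groups, and let $\varphi(s)\ne0$. For a suitable $K$ as above, some half-space $C$ crosses none of its translates and has $[C](s)\neq0$.
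\end{lemma}
\pf Let $L=\ker\varphi$ and $\varphi(t)=1$.

\smallskip
{\it Each finitely generated $P\le L$ lies in a one-ended finitely generated subgroup of $L$.}
By \cite{BS}, $G$ is an HNN extension with finitely generated vertex and edge groups in $L$. Over these groups and over the boundary groups, $\cF_L$ is a direct sum of coinduced modules, so it has no cohomology in positive degrees. Hence
$$H_1(L;J^L)=H_1(G;\cF_L)=H^2(B,S;\cF_L)=0.$$
Take $J=H^1(P;\Q L)$. The identity in $H_1(P;J^L)=\mathrm{Hom}(J,J)$ dies in some finitely generated $P'$ with $P\le P'\le L$. This says that $H^1(P';\Q L)\to H^1(P;\Q L)$ is zero. So $P$, which we may take non-trivial, is elliptic in every free splitting of $P'$. It therefore lies in a one-ended free factor.

\smallskip
{\it The complex.}
Apply this to a $P$ which generates $G$ together with $t$ and contains the boundary groups. Let $L_0$ be generated by many consecutive $t$-conjugates of a one-ended group containing $P$ and $tPt^{-1}$. For an interval $I$ put $L_I=\langle t^iL_0t^{-i}:i\in I\rangle$. For bounded $I$ this group is one-ended.

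As in \cite{BS}, build $K$ from $t$ and generators of $L_0$, so that $\varphi$ extends to a height function on $Y$ which varies by at most one on each cell and is constant on the collars. The part of $Y$ over $I$ has a preferred component $Y_I$, with stabilizer $L_I$. Since $H_1(Y)=0$, the components over $(-\infty,n]$ and $[n,\infty)$ form a tree, and $L=L_{\le n}*_{L_n}L_{\ge n}$.

\smallskip
{\it Upper groups.}
Consider the groups $Q=\langle\mathcal B,L_{\ge0}\rangle$, with $\mathcal B\subset L$ finite, such that $tQt^{-1}\subset Q$ and $Q_n=\langle\mathcal B,L_{[0,n]}\rangle$ is one-ended for large $n$. For large $n<m$ we have $Q_m=Q_n*_{L_n}L_{[n,m]}$. So
$$\beta(Q)=b(Q_n)-b(L_{[0,n]})$$
does not depend on $n$. The kernel of $H_1(L_{[0,n]};D)\to H_1(L_{\le n};D)$ has dimension at most $b(L_0)$, so $\beta\ge-b(L_0)$. Choose $Q$ with least $\beta$.

For large $n$, the tree shows that $Y-QY_{\ge n}$ is a union of mutually non-adjacent $Q$-translates of a set with stabilizer $Q_n$. Inside that set, $Q$-cuts and $Q_n$-cuts are the same thing. Hence $\Lambda=Y-QY_{\ge0}$ is, up to a $Q$-finite set, a union of finitely many $Q$-orbits of atoms of $Q_n$. We call these the {\em low atoms} of $Q$. They do not depend on $n$, and they are half-spaces whose groups lie in $Q$.

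Choose a connected subcomplex $A$, the $Q$-orbit of $Y_{\ge0}$ and of finitely many cells, such that each component of $Y-A$ contains at most one low atom. Every cell is carried into $Y_{\ge0}$ by all high powers of $t$, so we can arrange $tA\subset A$. The elements $\ell\in L$ with $A\cap\ell A\ne\emptyset$ form finitely many double cosets of $Q$.

\smallskip
{\it Removing crossings.}
Suppose $C$ crosses $gC'$, where $C,C'$ are low atoms and $g\in G$. By symmetry we may assume $g=\ell t^j$ with $\ell\in L$ and $j\ge0$. As $t^jA\subset A$, we have $\ell\notin Q$ and $A\cap\ell A\neq\emptyset$.

Adjoin to $Q$ the elements $t^i\ell t^{-i}$, $i\ge0$, of which only finitely many are new. Call the result $Q'$. For large $m$, Lemma \ref{zip} applies each time one of them is adjoined to $Q_m$, with the half-spaces $t^iC$ and $t^{i+j}C'$. So $Q'$ is an upper group, and by minimality $b$ is constant at each step. Since the set $\Lambda$ of $Q'$ lies in every $Q'$-translate of that of $Q$, the lemma shows that $Q'A$ separates the low atoms of $Q'$ from one another.

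The complex $Q'A$ is connected, is carried into itself by $t$, and determines fewer double cosets. After finitely many repetitions no crossing is left. The class of the invariant cut $\Lambda$ restricts to $-\varphi$ on $G$, so some low atom has $[C](s)\ne0$. $\Box$

\medskip
We shall cut and glue pairs along compact subsurfaces $\Sigma$ of their boundaries. Gluing preserves duality. So does cutting, provided the pieces are $\pi_1$-injective and the Mayer--Vietoris boundary of $[B]$ is $[\Sigma]$. This follows from the five lemma (compare \cite{Wl}), since a module over a subgroup is a summand of the restriction of its induced module.

\begin{lemma}\label{split}
Let $(B,S)$ be a good pair with group $H\ne1$.
\begin{enumerate}
\item If $H$ is not one-ended, the pair can be cut along a disc, so that $H$ splits non-trivially.
\item If $H$ is one-ended, then $S$ is $\pi_1$-injective, and the pair can be cut along a connected $\pi_1$-injective surface $\Sigma$ whose dual class $H\to\Z$ is non-zero on $S$.
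\end{enumerate}
\end{lemma}
\pf Duality gives $H_2(\widetilde S)=0$, so $S$ contains no sphere. It also shows that the restriction $H^1(H;\Z H)\to H^1_c(\widetilde S)\cong H_1(\widetilde S)$ is bijective.

1. Make $S$ transverse to a free splitting of $H$. This yields a simple closed curve with a closed lift $\gamma$ which is non-zero in $H_1(\widetilde S)$. Let $u$ be an integer-valued function on the covering of $K_0$, with finite coboundary, which on $\widetilde S$ jumps by one across $\gamma$ and nowhere else.

By injectivity of the restriction, a function with finite coboundary which is locally constant on $\widetilde S$ is constant there. Applying this to the superlevel sets of $u$, we may assume that $u$ takes only the values $0,1$. For $g\ne1$, let $a$ be the value of $gu$ on $\gamma$, and $a'$ that of $u$ on $g\gamma$. Then $(u-a')(gu-a)$ is locally constant on $\widetilde S$, hence zero there.

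So the translates of $u$ are nested on $\widetilde S$. Their dual tree gives a free splitting which meets $S$ exactly in the image of $\gamma$.

2. Here $H_1(\widetilde S)=0$, so $S$ is $\pi_1$-injective. By duality some surjection $\varphi:H\to\Z$ is non-zero on a loop $s\subset S$. Let $c_i\subset S$ be disjoint essential curves dual to $\varphi|S$. Along an annular neighborhood of each $c_i$ attach $T_i\times I$, where $T_i$ is a torus with one hole.

The resulting pair has $\pi_1$-injective boundary. Its group $G$ is obtained by amalgamating free groups to $H$ over cyclic groups. So $G$ is locally indicable \cite{KS}, and it is good by the Mayer--Vietoris sequence. The map $\varphi$ extends to $G$, trivially on the new boundary. Lemmas \ref{periodic} and \ref{tree} give a $G$-tree.

The two sides of a lift $\ell\subset\widetilde S$ of $c_i$ lie in boundary planes of the new pair, and so determine two vertices. The copy $T_\ell$ of $\pi_1T_i$ at $\ell$ fixes both. Map $\widetilde S$ to the tree by sending a strip around $\ell$ onto the segment between these vertices. Since $[C](s)\neq0$, the loop $s$ crosses the $H$-orbit of some edge $e$ with non-zero algebraic count. Collapse all other $H$-orbits of edges.

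Let $R$ be the stabilizer of $e$ in $G$. The action of $R$ on its minimal subtree in the Bass--Serre tree of the amalgam is dual to disjoint simple closed curves \cite[4.12.1]{ZVC}. If the segment of $\ell$ contains $e$, then $T_\ell\subset R$. So that minimal subtree contains the edge $\ell$, with its full stabilizer, and hence the vertex fixed by $H$.

Thus $H\cap R=\pi_1\Sigma$ for a compact surface $\Sigma$, and the curves of $S$ lying over $e$ go homeomorphically to distinct components of $\bd\Sigma$. Their sum bounds the Mayer--Vietoris boundary of $[B]$. So $\Sigma$ is orientable, these curves make up all of $\bd\Sigma$, and that class is $[\Sigma]$. $\Box$

\medskip
\noindent{\it Proof of Proposition \ref{real} from the Lemmas:}
A good pair with trivial group is equivalent to a ball. Suppose the proposition fails. Cutting along discs terminates by Grushko's theorem. So Lemma \ref{split} gives an infinite sequence of one-ended counterexamples $P_i$, where $P_{i+1}$ is a piece of $P_i$ cut along a surface $\Sigma_i$ and some discs.

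Up to homotopy, $P_i$ is the union of $P_{i+1}$ and a {\em layer}, along $\bd P_{i+1}$. The components of the layers satisfy duality, and the surfaces $\bd P_i$ are $\pi_1$-injective in $P_0$. Choose a component $S_i$ of $\bd P_i$ on which the class $\varphi_i$ dual to $\Sigma_i$ is non-zero. The component $E_i$ of the layer which contains $S_i$ also meets $\bd P_{i+1}$, where $\varphi_i$ vanishes.

Represent $[P_0]$ by a map from a compact 3-manifold $N$, possibly disconnected. By asphericity we may take its components irreducible. Given $n$, make the preimages of $\bd P_1,\dots,\bd P_n$ incompressible. For $0<i<n$ some complementary region maps to $E_i$ with non-zero degree. It is not a product $F\times I$, for otherwise $\varphi_i$ would vanish on a subgroup of finite index in $\pi_1S_i$. For large $n$ this contradicts Kneser--Haken finiteness. $\Box$

\section{Proof of Proposition 2.2}

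For a connected space $O$, let $\Gamma(O)$ be the largest locally indicable quotient of $\pi_1O$. Local indicability is closed under extensions, so the kernel has no non-trivial locally indicable quotient.

\begin{lemma}\label{acyclic}
Let $O$ be a connected non-compact oriented generalized 3-manifold. Suppose that for some $\varphi\in H^1(O;\Z)$ the map $\cap\varphi:H_2(O;\Bbbk)\to H_1(O;\Bbbk)$ is injective for every field $\Bbbk$. Then the $\Gamma(O)$-covering $Y$ of $O$ is acyclic, and $\Gamma(O)$ is good.
\end{lemma}
\pf By duality, the equivariant chain complex of $Y$ is equivalent to a free complex $C_2\stackrel{d}{\to}C_1\to C_0$. Let $\widehat O$ be the covering with group $\Gamma_0=\ker\varphi\le\Gamma(O)$. We claim $H_2(\widehat O;\Bbbk)=0$. This is clear if $\varphi=0$. Otherwise it is a submodule of a free $\Bbbk[t^{\pm1}]$-module on which $t-1$ is onto, by the Wang sequence.

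So $d$ is injective after tensoring with $\Bbbk$ over $\Gamma_0$. For locally indicable groups this implies that $d$ is injective over $\Bbbk\Gamma_0$ \cite{HS}. It is also injective over the division ring of $\Gamma_0$, because the $L^2$-rank of a matrix is at least the rank of its augmentation \cite[\S8]{JLA}. The division ring $D$ of $\Gamma(O)$ is obtained by Ore localization, so $H_2(O;D)=0$.

Finally, $H_2(Y;\Bbbk)=0$ for all $\Bbbk$ shows that $H_2(Y)=0$ and that $H_1(Y)$ is torsion-free. Being locally indicable, $H_1(Y)$ is zero. $\Box$

\begin{lemma}\label{absolute}
If a good group $\Gamma$ has a dual complex and $H_2(\Gamma)\neq0$, then some half-space $C$ with $[C]\neq0$ crosses none of its translates.
\end{lemma}
\pf Some finitely generated one-ended subgroup carries a non-zero class. By Lemma \ref{atoms} and Proposition \ref{real} it is a 3-manifold group, so it contains a closed orientable surface group with non-zero class. Thus there are one-ended finitely generated subgroups having an atom with non-zero class. By summing translates, one sees that this property passes to finitely generated overgroups.

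Choose such a one-ended $Q$ with least $b(Q)$, and take $A$ from Lemma \ref{atoms}. If an atom crosses the $g$-translate of an atom, then $g\notin Q$ and $A\cap gA\ne\emptyset$. Replace $Q$ by $Q'=\langle Q,g\rangle$ and $A$ by $Q'A$. By Lemma \ref{zip}, $b$ is unchanged and the connected complex $Q'A$ separates the atoms of $Q'$. The finite number of double cosets of elements $g$ with $A\cap gA\neq\emptyset$ has dropped, so the process stops. $\Box$

\begin{lemma}\label{prepare}
Let $Z_1,\dots,Z_n$ be a system with neighborhoods $U_a$. There are continua $C_a$ and disjoint connected open sets $O_a\supset C_a$, for $0\le a\le n$, such that:
\begin{enumerate}
\item $Z_a\subset C_a\subset O_a\subset U_a$ for $a\ge1$;
\item $C_0$ and $X-\bigcup O_a$ are connected and carry $\pi_1X$;
\item there are clasps $(\alpha_a,\beta_a)$, $a\geq1$, in disjoint open sets, with $\alpha_a\subset C_a$ and $\beta_a\subset C_0$;
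\item each $V_a=O_a-C_a$ is connected.
\end{enumerate}
\end{lemma}
\pf We use Remark \ref{facts}. Choose a clasp in each $U_a-Z_a$, and join $\alpha_a$ to $Z_a$. Join the $\beta_a$ and loops generating $\pi_1X$ to form a further member $Z_0$. In the complement of this system choose a continuum which carries $\pi_1X$ and contains everything outside thin neighborhoods of the members. Add to it the complementary components which miss the system. The others are the $O_a$.

Then $H^1_c(O_a)=H^1(X,X-O_a)=0$, so $O_a$ has one end. Let $C_a$ be a continuum neighborhood of the $a$-th member, together with its relatively compact complementary components in $O_a$. $\Box$

\medskip
\noindent{\it Proof of Proposition \ref{model} from the Lemmas:}
Let $\Xi=X-\bigcup C_a$, and let $\sigma_a\in H_2(V_a)$ be the class separating $C_a$ from $X-O_a$. Over any field, duality shows that $H_2(O_a)=0$, that $\sigma_a$ generates $H_2(V_a)$, and that $\sigma_1,\dots,\sigma_n$ is a basis of $H_2(\Xi)$.

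Let $\varphi_a,\psi_a$ be the classes dual to discs bounded by $\alpha_a,\beta_a$ in the open set of the clasp. For $a,b,c\geq1$, the number $\langle\varphi_a\psi_b,\sigma_c\rangle$ is $\pm1$ if $a=b=c$, and zero otherwise. Also $\langle\varphi_a\psi_b,\sigma_0\rangle=\pm\delta_{ab}$. So $\varphi=\sum\varphi_a$ satisfies the hypothesis of Lemma \ref{acyclic} on $\Xi$ and on each $V_a$, and $0$ satisfies it on each $O_a$.

\smallskip
{\it Splitting a shell.}
Let $V=V_a$ and $\Gamma=\Gamma(V)$, with acyclic covering $Y$. The ENR $V$ has the proper homotopy type of a locally finite complex, which is a dual complex for $\Gamma$. It has two ends, and $H^1_c(V)\cong\Z$ maps to zero in $H^1(V)$.

By Lemmas \ref{absolute} and \ref{tree}, $\Gamma=\Gamma^-*_{\pi_1F}\Gamma^+$ for a closed surface $F=F_a$, and there is an acyclic map
$$V\to B\Gamma=B\Gamma^-\cup_FB\Gamma^+$$
which sends neighborhoods of the two ends to opposite sides. The covering $V_F=Y/\pi_1F$ has an end on each side of $F$, and $H^1_c(V_F)=H_2(F)$. So $F$ is orientable, $V_F$ has exactly two ends $\infty^\pm$, and their separating class is dual to $[F]$. In particular $[F]=\sigma_a$ in $H_2(\Gamma)$.

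With any coefficients over $\pi_1F$, the restrictions $\rho_\pm:H^*(F)=H^*(V_F)\to H^*(\infty^\pm)$ are bijective. To see this, note that the composite of $\rho_\pm$ with the coboundary into $H^{*+1}_c(V_F)=H_{2-*}(F)$ is $\pm\cap[F]$, which is bijective. The exact sequence of $V_F$ relative to its ends then gives the claim.

\smallskip
{\it The pieces.}
Let $O$ be $\Xi$ or some $O_a$. For each shell $V\subset O$, let $\Gamma^-$ denote the side facing $O-V$. Replace $V$ by its covering $Y/\Gamma^-$, attached to $O-V$ by the homeomorphic lift of a neighborhood of that end. The result is a generalized manifold $O^\flat$ with a local homeomorphism to $O$. Its ends are the ends $\infty^+$ of the spaces $V_F$.

Attach the spaces $B\Gamma^-$ to $O^\flat$, and the spaces $B\Gamma$ to $O$, by homotopy pushouts. This does not change homology with local coefficients, and the second space is the first with the $B\Gamma^+$ attached along the surfaces $F$. Since $[F]\neq0$ in $B\Gamma^+$, the map $H_2(O^\flat;\Bbbk)\to H_2(O;\Bbbk)$ is injective. So Lemma \ref{acyclic} applies to $O^\flat$.

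Put $B=B\Gamma(O^\flat)$, and let $S$ be the union of the surfaces $F$. The computation at the ends gives $H^*(B,S;L)\cong H^*_c(O^\flat;L)$. Duality in $O^\flat$ now makes $(B,S)$ a good pair. Let $M_O$ be the manifold given by Proposition \ref{real}.

\smallskip
{\it Assembly.}
Glue the $M_O$ along the $F_a$ to obtain $M$, and put $W_{Z_a}=M_{O_a}$ for $a\geq1$. Let $X^+$ be $X$ with each $B\Gamma(V_a)$ attached along $V_a$. The surfaces $F_a$ divide $X^+$ into the pushouts built above from the $O^\flat$. Each of these maps to its $M_O$, identically on $S$. The composite $g:X\to X^+\to M$ has degree one, and satisfies (M1) after a push along collars.

At each stage the maps only pass to largest locally indicable quotients. So maps to targets extend across them, which is (M2).

Finally, $g|O_a$ extends over $O_a\cup B\Gamma(V_a)$. The group of this space is a quotient of $\pi_1O_a$, and the preimage of $W_{Z_a}$ in it is connected. This gives (M3). $\Box$

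\section{Proof of Proposition 2.3}

For $\sigma\in H_2(A)$, let $x(A,\sigma)$ be the least value of $\chi_-=\sum\max(0,-\chi)$, summed over components, among singular closed oriented surfaces representing $\sigma$. Let $\|\sigma\|_A$ be the maximum of $x(T,f_*\sigma)$ over all maps $f$ from $A$ to targets. Maps do not increase either number.

\begin{lemma}\label{gabai}
If $N$ is a compact 3-manifold and $\sigma$ is a sum of boundary components, then $\sigma$ is represented by an embedded surface with $\chi_-\le\|\sigma\|_N$.
\end{lemma}
\pf Map $N$ to the wedge of those prime summands $N_i$ which have boundary. This wedge is a target, and cutting at the wedge point shows that $x$ is additive on it. By \cite[Corollary 6.18]{Ga}, $x(N_i,\sigma_i)$ is realized by an embedded surface. Add suitable summing spheres. $\Box$

\begin{lemma}\label{barrier}
Let $A,A'\subset X$ be disjoint closed sets, and let $\cZ$ be a system no member of which meets both. There exist
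\begin{enumerate}
\item a function $\lambda:X\to[-1,1]$ equal to $-1$ on $A$, to $1$ on $A'$, and to $\pm1$ on each member of $\cZ$, and numbers $0<r<r'<1$;
\item a system $\cZ'$ in $\{r'<|\lambda|<1\}$, with members as small as we wish;
\item a map $f$ from $X-\bigcup\cZ'$ to a target $T$,
\end{enumerate}
such that $x(T,f_*\sigma)\ge\|\sigma\|_{\{|\lambda|<r\}}$, where $\sigma$ is the class separating the two sides.
\end{lemma}
\pf Choose $\lambda$. The integer $\|\sigma\|_{\{|\lambda|<r\}}$ is monotone in $r$, so it has the same value $m$ at some $r<r'<r''<1$. Let $f_0:\{|\lambda|<r''\}\to T_0$ realize it.

Take a fine complex $P$ with disjoint full subcomplexes $P_1\supset p\{|\lambda|\le r'\}$ and $P_2\supset p\{|\lambda|=1\}$, where $q(P_1)\subset\{|\lambda|<r''\}$. Let $L$ be the graph dual to the 2- and 3-simplices not in $P_1\cup P_2$. Then $P-L$ retracts onto $P_1\cup P_2\cup P^{(1)}$. So $f_0q|P_1$ extends to a map $P-L\to T_0$.

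We now break up $L$. In a small ball around the midpoint of each edge, take an equatorial disc with $N$ trivial handles, and call it $\Sigma_N$. It divides the ball into two handlebodies. Replace the arc of $L$ by spines of these handlebodies, joined to the two poles. The complement of this tangle in the ball deforms to $\Sigma_N$, whose boundary is the meridian. The new graph $L'$ has small components.

So $P-L'$ maps to the space $T$ obtained from $T_0$ by attaching a copy of $\Sigma_N$ along each meridian which is essential in $T_0$. This is a target by \cite{KS}.

Cut a singular surface in $T$ along these meridians. A piece which maps to a copy of $\Sigma_N$ with non-zero degree has genus at least $N$. A piece of degree zero can be mapped into the meridian instead, without changing the homology class. So for large $N$ our class still has $x\geq m$ in $T$.

Compose with $p$. Finally use Remark \ref{facts}(4) and (2) to replace $p^{-1}(L')$, inside small neighborhoods of its pieces, by a system $\cZ'$. $\Box$

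\begin{rem}\label{surface}{\rm
Take a model of a system containing $\cZ\cup\cZ'$, such that the neighborhoods of the members of $\cZ\cup\cZ'$ miss $\{|\lambda|\le r'\}$. In $M-W(\cZ\cup\cZ')$, the class $g_*\sigma$ is the boundary of the $W_Z$ on the negative side. By Lemma \ref{gabai} it is represented there by an embedded surface $F$ with $\chi_-(F)\le\|\sigma\|_{\{|\lambda|<r\}}$.

By (M2), $F$ minimizes $\chi_-$ even in the larger manifold $M-W(\cZ')$. Hence {\em its components of genus at least two are $\pi_1$-injective in $M-W(\cZ')$}.}
\end{rem}

Let $P$ be a fine complex with oriented edges. A {\em mesh} is a system with one member $Z_v\ni q(v)$ for each vertex $v$, lying close to the image of the star of $v$, such that for each edge $e=vw$ there are two clasps $(\alpha^i_e,\beta^i_e)$, in disjoint tiny open sets, with $\alpha^i_e\subset Z_v$ and $\beta^i_e\subset Z_w$. Meshes exist by Remark \ref{facts}, after perturbing $q$. In a model we write $W_v$ for $W_{Z_v}$, and we denote $g\alpha^i_e$ by $\alpha^i_e$ as well.

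Apply (M2) to the circle-valued maps dual to discs bounded by the $\beta^i_e$. It shows that $\alpha^1_e,\alpha^2_e$ are independent in $H_1(M-W_w;\Q)$. By duality, $W_w$ contains two loops whose matrix of intersection numbers with discs bounded by the $\alpha^i_e$ is non-singular.

\begin{df}{\rm
Let $\tau$ be a simplex of $P$. An open set $R\subset M$ is {\em adapted to $\tau$} if the $W_v$, $v\in\tau$, lie in one component of $R$ and have homeomorphic lifts $\widetilde W_v$ to its universal covering with the following property. For each edge $e=vw$ of $\tau$, the lifts of the $\alpha^i_e$ in $\widetilde W_v$ have linking number zero with all loops in all lifts of $W_w$ other than $\widetilde W_w$.}
\end{df}

They then link $\widetilde W_w$ with rank two. So $\widetilde W_v$ determines $\widetilde W_w$, and we call these lifts {\em linked}.

\begin{lemma}\label{adapted}
\begin{enumerate}
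\item Suppose that $q(\tau)$, the $U_{Z_v}$ for $v\in\tau$, and discs bounded by the relevant $\alpha^i_e$ lie in a connected open set $B'$ which is null-homotopic in $B$. If $R$ is obtained from $M$ by removing some $W_Z$ with $U_Z\cap B=\emptyset$, then $R$ is adapted to $\tau$. The lifts of $gq(e)$ join linked lifts.
\item If $R$ is adapted to $\tau$, so is every larger open set, and linked lifts go to linked lifts.
\item If $R$ is adapted to $\tau$, so is every open $R'\subset R$ which contains the $W_v$, $v\in\tau$, and whose components are $\pi_1$-injective in $R$.
\end{enumerate}
\end{lemma}
\pf 1. Lift $g|B'$. By (M1) and (M3) the lift meets only one component $\widetilde W_v$ over $W_v$. As $g$ has degree one, this component projects homeomorphically. The lifted discs miss all the other components.

2. Linking numbers add under the map of universal coverings.

3. The components of the preimage of $R'$ are simply connected. So $\alpha^i_e$ bounds a disc in the component containing $\widetilde W_v$. This disc meets $\widetilde W_w$, which therefore lies in the same component. $\Box$

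\begin{lemma}\label{tori}
In a model of a system containing a fine mesh, let $F$ be a sphere or torus missing all the $W_v$. Then $F$ separates $M$, with all the $W_v$ on one side. If $F$ is a sphere, the other side is a ball.
\end{lemma}
\pf Pass to the covering determined by intersection number with $F$, or to the universal covering if $F$ is a sphere. The lifts of $F$ are compact and separate.

Suppose one of them separates linked lifts of $W_v$ and $W_w$, and let $E$ be the side of $W_w$. The discs bounded by the $\alpha^i_e$ meet $E$ in relative cycles, whose boundaries lie in $\ker(H_1F\to H_1E)$. This kernel has rank at most one. So a non-trivial combination gives a closed cycle having non-zero intersection with a loop in the lift of $W_w$. But that loop is null-homotopic.

Hence the lifts of the edges $gq(e)$ have both ends on the same side of each lift of $F$. These edges form a connected graph which carries $\pi_1M$, since $g$ has degree one. The first assertion follows. For a sphere it also follows that one side carries $\pi_1M$, so the other is a homotopy ball. $\Box$

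\begin{lemma}\label{epsmap}
For every $\epsilon>0$ there is a map from $X$ to a closed connected 3-manifold whose point inverses have diameter less than $\epsilon$.
\end{lemma}
\pf Points do not separate $X$ locally. By compactness we can therefore choose $r\ll\epsilon$ so that the following holds for every sufficiently fine $P$ and every simplex $\tau$. The simplices at distance at least $4r$ from $\tau$ contain a connected graph $G_\tau$ which carries $\pi_1X$ and contains all vertices at distance at least $\epsilon/4$ from $\tau$. (Distances are measured through $q$.)

Choose an $r/4$-dense set $x_1,\dots,x_n$. Let $A_t$ be the closed $r$-ball about $x_t$, and $A'_t$ the complement of the open $2r$-ball. Let $B_\tau$ be the $r/8$-neighborhood of $q(\tau)$. Take $P$ and a mesh so fine that Lemma \ref{adapted}(1) applies with $B=B_\tau$. Say that $t$ {\em avoids} $\tau$ if $B_\tau$ lies in $A_t$ or in $A'_t$.

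For $t=n,n-1,\dots,1$, in this order, apply Lemma \ref{barrier} to $A_t,A'_t$ and to the system formed by the mesh and $\cZ_{t+1},\dots,\cZ_n$. This gives $\cZ_t$, with members of diameter less than $r$. Take a model of the whole system, with thin neighborhoods. Remark \ref{surface} gives surfaces $F_t$, from which we discard spheres and tori. They have three properties.
\begin{enumerate}
\item[(a)] $F_t$ misses the $W_v$, and misses $W(\cZ_s)$ for $s\ge t$.
\item[(b)] $F_t$ is $\pi_1$-injective in $M-W(\cZ_t)$.
\item[(c)] If $Z_v\subset A_t$ and $Z_w\subset A'_t$, every path from $W_v$ to $W_w$ meets $F_t$ an odd number of times. Discarding does not affect this, by Lemma \ref{tori}.
\end{enumerate}

{\it Making the surfaces compatible.}
We modify the surfaces, inductively on $m$, so that for every $\tau$ the set
$$R_m(\tau)=M-\bigcup_{t\le m}F_t-\bigcup_{t>m}W(\cZ_t)$$
is adapted to $\tau$. Both unions run over the $t$ which avoid $\tau$. At stage $m$ the surfaces $F_t$, $t\ge m$, are still unchanged. The others satisfy (c) and miss the $W_v$ and the $W(\cZ_s)$, $s\geq m$. The case $m=0$ is Lemma \ref{adapted}(1).

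Put $F_1,\dots,F_{m+1}$ in general position. Suppose a curve of some $F_t\cap F_{m+1}$, $t\le m$, bounds a disc $\Delta\subset F_{m+1}$. Choose $\Delta$ so that its interior contains no whole curve of this kind, for any $t$. Compress $F_t$ along $\Delta$.

The other surfaces meet $\Delta$ only in arcs. So, if $t$ avoids $\tau$, the components of $\Delta\cap R_m(\tau)$ are open discs. Cutting $R_m(\tau)$ along them gives $\pi_1$-injective pieces, and these lie in the new $R_m(\tau)$. By Lemma \ref{adapted} the new set is adapted to $\tau$.

After finitely many compressions, all the curves are essential in $F_{m+1}$. Then the components of $F_{m+1}\cap R_m(\tau)$ are $\pi_1$-injective in $F_{m+1}$. If $m+1$ avoids $\tau$, they are $\pi_1$-injective in $R_m(\tau)$ by (b). So $R_m(\tau)-F_{m+1}$ is adapted to $\tau$, and so is the larger set $R_{m+1}(\tau)$.

\smallskip
{\it The map.}
If $\tau'$ is a face of $\tau$, then $R_n(\tau')\subset R_n(\tau)$. Put $j(v)=gq(v)$. Send each edge $e$ to a path in $R_n(e)$ which joins linked lifts. By Lemma \ref{adapted}(2), $j$ extends over each triangle $\tau$ within $R_n(\tau)$, and $j(e)$ is homotopic to $gq(e)$ in $M$.

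Let $N_\tau$ be a regular neighborhood, in $R_n(\tau)$, of the image of the 2-skeleton of $\tau$. If $\tau,\tau'$ are at distance at least $4r$, some $t$ avoids both, on opposite sides. So $N_\tau\cap N_{\tau'}=\emptyset$ by (c).

Let $\widehat N_\tau$ be the complement of the component of $M-N_\tau$ which contains $j(G_\tau)$. As $j(G_\tau)$ carries $\pi_1M$, every sphere in $\widehat N_\tau$ bounds a ball there. So $j$ extends over each 3-simplex $\tau$ within $\widehat N_\tau$.

If $\tau,\tau'$ are at distance at least $\epsilon/4$, then $N_{\tau'}$ lies outside $\widehat N_\tau$ and conversely. The connected sets $\widehat N_\tau$ and $\widehat N_{\tau'}$ are therefore disjoint. The required map is $jp$. $\Box$

\medskip
\noindent{\it Proof of Proposition \ref{approx} from the Lemmas:}
Let $k:X\to M$ have very small point inverses. Since $X$ is an ANR, there is a map $h$ from a neighborhood of $k(X)$ to $X$ with $hk$ close to the identity. This neighborhood has $H_3\neq0$, so it is $M$, and $k$ has degree $\pm1$.

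Let $O$ be a component of the $h$-preimage of a small open set. Then $k^{-1}(O)$ is null-homotopic in a small connected set, whose image under $k$ lies in an open set $O'\supset O$ with $h(O')$ small.

The degrees of the components of $k^{-1}(O)$ over $O$ add up to $\pm1$, and the order of the image of $\pi_1O$ in $\pi_1O'$ divides each of them. So $O$ lifts to the universal covering of $O'$. As $O$ has the homotopy type of a 2-complex, the only obstruction to contracting it there lies in $H^2(O;\pi_2O')$. It vanishes on $k^{-1}(O)$, and a proper map of degree $\pm1$ is injective on cohomology. So $O$ is null-homotopic in $O'$.

Since $k$ is onto, points with close $h$-images are joined by paths with small $h$-images. A small homotopy $kh\simeq id$ can now be built over the skeleta of a fine triangulation of $M$. $\Box$

\section{Proof of Proposition 2.4}

Let $h:M\to X$ and $h':M'\to X$ be $\eta$-equivalences with inverses $k,k'$. We shall make finitely many choices in $X$, starting from a scale $\mu$, and choose $\eta$ last. A subset of $M$ or $M'$ is {\em small} if the diameter of its image in $X$ is bounded by a quantity which depends only on $X$ and $\mu$ and tends to $0$ with $\mu$. The word {\em close} is used in the same way. The bounds will be increased a fixed finite number of times.

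Two properties pass from $X$ to $M$ and $M'$. First, close points are joined by small paths. Second, a small compact set has one complementary component, its {\em outside}, which carries the fundamental group and contains all but a small set.

\begin{df}{\rm
A {\em matching along} a compact polyhedron $C\subset M$ consists of a homeomorphism $\psi:M\to M'$, a map $\phi:M\to M'$ with $h'\phi$ close to $h$, and a homotopy from $\phi$ to $\psi$ which is stationary near $C$ and keeps $M-C$ in $M'-\psi(C)$.}
\end{df}

A matching along $C$ is also one along any subpolyhedron. Our aim is a matching along a polyhedron whose complementary components are small.

\begin{lemma}\label{start}
Let $\cZ$ be a system with small neighborhoods $U_Z$. If $\eta$ is small enough, there are compact connected 3-submanifolds $W_Z\subset h^{-1}(U_Z)$, containing $h^{-1}(Z)$ and $k(Z)$, and a matching along $W(\cZ)$.
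\end{lemma}
\pf Put $\phi=k'h$ and $\phi'=kh'$. Apply Lemma \ref{prepare}, and fix $a$.

Consider shells in $V_a$, each the complement of two continua containing $C_a$ and $X-O_a$. Thickening a shell does not increase $x(\cdot,\sigma_a)$. So there are arbitrarily long chains of shells, each relatively compact in the next, on which this number is constant.

For small $\eta$ we obtain such chains $V_1\subset V_2\subset\dots\subset V_{20}$ in $M$, and $V'_1\subset\dots\subset V'_{20}$ in $M'$, all with the same value of $x$. We choose them so that images and preimages under $\phi$, $\phi'$ and the homotopies $\phi'\phi\simeq id$, $\phi\phi'\simeq id$ raise the index by at most one. These shells have $H_2=\Z$. They are irreducible, since one complementary continuum carries the fundamental group and the other links it.

By \cite{Ga}, $V'_1$ contains a connected separating surface $F'$ realizing $x$. It is $\pi_1$-injective in every $V'_i$, so $\phi'|F'$ is $\pi_1$-injective in $V_3$. The inclusion of $\phi^{-1}(F')\subset V_2$ into $V_3$ is homotopic to $\phi'\phi$.

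Deform $\phi$ on $V_3$, within $V'_4$, so as to make this preimage incompressible in $V_3$ and free of spheres. The group of each new component is generated by loops of the old surface, so its inclusion still equals $\phi'\phi$ on $\pi_1$. Hence $\phi$ maps each component $\pi_1$-injectively to $F'$. The degree is $\pm1$, because the component is embedded and connected. So all the components are homotopic to $\phi'|F'$, and they are parallel in $V_3$.

The group $\pi_1F'$ is its own normalizer in $\pi_1V'_4$. Indeed, an infinite cyclic extension would have cohomological dimension three, and a proper finite extension would make $[F']$ imprimitive. So the product between the two extreme components can be mapped into $F'$ rel boundary. We can thus arrange that $\phi^{-1}(F')$ is a single surface $F$, mapped homeomorphically.

Do this for every $a$. Now $\phi$ maps the pieces of $M$ to those of $M'$ with degree one, so it is onto on their groups. The same argument, applied to $\phi'$ and $F$, gives a surface isotopic to $F'$ and surjections in the other direction. The groups are Hopfian, so $\phi$ is an isomorphism on each of them.

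The pieces are irreducible by Lemma \ref{prepare}(2) and (3). By Waldhausen's theorem \cite[13.6]{He}, $\phi$ is homotopic rel boundary to a homeomorphism on each piece. Let $W_{Z_a}$, $a\ge1$, be the piece around $h^{-1}(C_a)$. The modifications in these pieces and in their shells are small, and we incorporate them in $\phi$. The remaining ones, including those in the shell with $a=0$, form the homotopy to $\psi$. $\Box$

\medskip
From now on $\cZ$ contains a mesh, and $C$ contains its $W_v$. Lemma \ref{tori} holds in $M$, with $g=k$. Indeed, small sets are null-homotopic in $M$, so $M$ is adapted to all simplices, and composition with $h$ replaces (M2).

Every point is joined to some $W_v$ by a small path. An open set with small frontier which misses the $W_v$ cannot contain the outside of its frontier, so it is small. The same holds in $M'$ for the sets $\psi(W_v)$.

A sphere missing $C$ bounds a ball missing the $W_v$. To {\em reduce} $C$ is to delete its components lying in such balls. The complement then becomes irreducible. Such spheres can be surgered off $\pi_1$-injective surfaces. So reduction preserves the $\pi_1$-injectivity of any surface which is not itself in one of these balls.

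\begin{lemma}\label{local}
Let $\Sigma$ be a compact connected orientable surface, not a sphere or torus. Let $f,e:\Sigma\to N$ be homotopy equivalences to an irreducible 3-manifold which are homotopic rel boundary, with $e$ a proper embedding. Let $V$ be a compact connected neighborhood of their images which contains every relatively compact complementary component missing $\bd N$. Then $f$ and $e$ are homotopic rel boundary in $V$.
\end{lemma}
\pf The manifold $V$ is irreducible, which settles the case of a disc.

Every torus in $V$ compresses in $N$, so it bounds a solid torus or a knot exterior contained in a ball. That region lies in $V$. Hence any Seifert submanifold of $V$ with incompressible boundary lies in one of these knot exteriors. By the torus theorem, each $\Z^2\le\pi_1V$ has trivial image in $\pi_1N$.

The group $H=f_*\pi_1\Sigma$ is a complement to the kernel of $\pi_1V\to\pi_1N$. Suppose $1\neq\kappa$ lies in this kernel and $\kappa y\kappa^{-1}\in H$, where $1\ne y\in H$. Projecting to $\pi_1N$ gives $\kappa y\kappa^{-1}=y$. Then $\langle\kappa,y\rangle\cong\Z^2$ has non-trivial image. This is impossible, so $H$ is malnormal.

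Give $V$ a metric with convex boundary, and replace $f$ by a least area map in its homotopy class rel boundary \cite{FHS}. Its lifts to the universal covering of $V$ are embedded. By malnormality two of them meet in a compact set, so by exchange of discs they are disjoint. Thus $f$ is now an embedding.

It is isotopic to $e$ by moves across product regions \cite[5.4, 5.5]{Wa}. These regions have their frontiers in $V$, so they lie in $V$. $\Box$

\begin{lemma}\label{add}
Suppose there is a matching along $C$. Let $\Sigma$ be a two-sided surface, properly embedded in $M-C$, such that $C\cup\Sigma$ is a polyhedron. Suppose that its components are small and $\pi_1$-injective in $M-C$. Suppose also that the closed ones have genus at least two and enclose disjoint sets, each containing some $W_v$. Then there is a matching along the reduction of $C\cup\Sigma$.
\end{lemma}
\pf We may assume that $C$ is reduced. Remove thin regular neighborhoods of $C$ and $\psi(C)$, obtaining manifolds $N,N'$ with irreducible components. All homotopies below are rel boundary.

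\smallskip
{\it $\psi|\Sigma$ is isotopic to an embedding $e$ which is close to $\phi|\Sigma$.}
Since $\dim X=3$, there are four families of disjoint small open sets such that the $\phi$-image of each component of $\Sigma$ lies in one of the sets. Assign each component to such a set.

For one set $O$, take least area representatives of the components assigned to it, in a metric on $N'$ made very large outside a compact neighborhood of their images in $O$. They stay in $O$. They are embedded and disjoint by \cite[\S\S5--7]{FHS}; see also \cite{JR}. (A double covering of a one-sided surface is pushed off itself.) So each family gives an embedded system.

We combine the four systems one at a time. If the next system meets the union of the previous ones, there is a product region between them, since it can be homotoped off that union \cite[\S5]{Wa}. Push the new system across an innermost such region, and repeat. It stays embedded. Each of its components ends up near the union of its old position and the earlier components which it met, so it stays small. The final embedding $e$ is homotopic, hence isotopic, to $\psi|\Sigma$. Change $\psi$ by this isotopy.

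\smallskip
{\it We may assume $\phi=\psi$ on $\Sigma$.}
Apply Lemma \ref{local} in the covering of $N'$ belonging to each component of $\Sigma$, taking for $V$ a thin neighborhood of the two images together with the required complementary components. Each of those components projects to an open set with small frontier which misses the $\psi(W_v)$. So $V$ has small image, and $\phi|\Sigma$ is carried to $e$ by a small homotopy. Extend this homotopy over a collar.

The space of maps from $\Sigma$ to $N'$ rel boundary is simply connected at $e$. For components with boundary this follows from asphericity. For closed ones we also use that their groups have trivial centralizer. So $\phi$ is homotopic to $\psi$ rel $\bd N\cup\Sigma$.

\smallskip
{\it Retraction.}
Let $Q$ be a piece of $N$ cut along $\Sigma$. Choose a lift $\widetilde Q$ to the universal covering, lift the homotopy, and put $\widetilde Q'=\widetilde\psi(\widetilde Q)$. There is a $\pi_1Q$-equivariant retraction $\rho$ onto $\widetilde Q'$ which sends each complementary component into the lift of $e(\Sigma)$ bounding it. Replace $\phi|Q$ by the map induced by $\rho\widetilde\phi$. It equals $\psi$ on $\bd Q$, and is homotopic to $\psi$ within $\psi(Q)$.

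It remains to check closeness. A point $y\in\widetilde Q$ is joined to $\bd\widetilde Q$ by a small path. Its $\widetilde\phi$-image is a small path ending in $\widetilde Q'$. If $\rho$ moves $\widetilde\phi(y)$ into a lift of a component of $e(\Sigma)$, this path meets that lift. The component is small, so the new value is close to the old one. $\Box$

\medskip
\noindent{\it Proof of Proposition \ref{rigid} from the Lemmas:}

\smallskip
{\it The choices in $X$.}
Take a complex $P$ which is fine at scale $\mu$. Its second derived subdivision decomposes it into handles, one for each simplex, and handles of equal index are disjoint. Let $X_1$ be the $p$-preimage of a slight enlargement of the 0- and 1-handles. Composing $p$ with a retraction gives $\rho:X_1\to P^{(1)}$.

The $\rho$-preimages of the middle thirds of the edges $e$ have small neighborhoods $O_e$ with disjoint closures. Define $\theta_e:X_1\cup(X-O_e)\to S^1$ by wrapping that middle third once around the circle and sending everything else to the base point. By Remark \ref{facts}, $\theta_e$ extends over the complement of a system in $O_e-X_1$. Call the members of these systems {\em rings}. Let $\Omega$ be a union of disjoint small neighborhoods of the rings, with closure missing $X_1$.

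Choose sets $A_1,A_2,A_3$, each a finite union of disjoint small continua with non-empty interior, as follows. The sets $A_1$ and $A_2$ come from the 3-handles and the 2-handles. They miss the rings and together contain $X-X_1-\Omega$. The set $A_3$ contains all the $\overline{O_e}$. Let $A'_j$ be the complement of disjoint thin neighborhoods of the components of $A_j$.

Choose a very fine mesh missing the rings, and enlarge it by joining each ring to a nearby member. We can arrange that no member meets both $A_j$ and $A'_j$, and that each component of $A_j$ contains a member. For $j=3,2,1$, apply Lemma \ref{barrier} to $A_j,A'_j$ and the system built so far, obtaining $\cZ_j$ with tiny members. Now choose thin neighborhoods, then $\eta$, and apply Lemma \ref{start} to the whole system.

\smallskip
{\it The surfaces.}
For each $j$, apply Lemma \ref{gabai} to a submanifold between $h^{-1}\{|\lambda|\le r+\eta\}$ and $h^{-1}\{|\lambda|<r'\}$. As in Remark \ref{surface}, with $fh$ in place of (M2), the resulting surface minimizes $\chi_-$ in $M-W(\cZ_j)$.

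Its components are small, and the preimage of each component of $A_j$ is enclosed by one of them. Let $F_j$ consist of the outermost of the components which enclose such a preimage. They have genus at least two by Lemma \ref{tori}, so they are $\pi_1$-injective in $M-W(\cZ_j)$. They miss the $W_v$, and miss $W(\cZ_i)$ for $i\ge j$.

\smallskip
{\it Adding a surface.}
Starting from the polyhedron of Lemma \ref{start}, perform the following operation for $j=1,2,3$. Make $F_j$ transverse to the current polyhedron $C$, and take a thin collar $F_j\times[-1,1]$ in which $C$ is a product.

Consider each component $\gamma$ of the graph $C\cap F_j$ which lies in a disc of $F_j$. Let $\Delta_\gamma$ be its union with the disc components of $F_j-\gamma$. Choose distinct heights $0<t_\gamma<1$, with $t_\gamma>t_{\gamma'}$ whenever $\gamma$ lies inside $\Delta_{\gamma'}$ and $\gamma\neq\gamma'$. Delete the sets $\gamma\times(-t_\gamma,t_\gamma)$ from $C$. Then add $F_j$ and the caps $\Delta_\gamma\times\{\pm t_\gamma\}$.

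The added part consists of disjoint small discs and of $\pi_1$-injective subsurfaces of $F_j$. So Lemma \ref{add} gives a matching along the reduction of the result. Finally, delete $W(\cZ_j)$.

Let $D_j$ be the polyhedron after step $j$, without what remains of the $W(\cZ_i)$. The components of $M-D_j$ arise from those of $M-(D_{j-1}\cup F_j)$ by adjusting collars, attaching small 2-handles (the layers between caps), and filling in balls which miss the $W_v$. These changes keep small components small.

\smallskip
{\it The components of $M-D_3$ are small.}
A component of $M-(D_1\cup F_2)$ is either small or contained in $h^{-1}(X_1)$. The changes just described create no new loops, and every added point is joined to the old component by a small path. Hence, in a component of $M-D_2$ which is not small, every path is homotopic rel ends to a product of a small path, a path $\gamma'$ in $h^{-1}(X_1)$, and another small path. The homotopy misses the $W_v$, so all the maps $\theta_eh$ are defined on it.

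Now take a path in such a component which is not enclosed by $F_3$ and does not meet it. It misses $h^{-1}(A_3)$, so every $\theta_eh$ is constant on it. Therefore $\rho h\gamma'$ crosses the edge $e$ algebraically zero times, unless $e$ is close to one of the two ends. The 1-chain $\rho h\gamma'$ joins these ends and is supported near them, so the ends are close. Thus all components of $M-(D_2\cup F_3)$, and hence of $M-D_3$, are small.

Let $\psi$ be the final homeomorphism. On $D_3$, the map $h'\psi$ is close to $h$. The image of each component of $M-D_3$ has small frontier and misses the $\psi(W_v)$, so it is small. Hence $h'\psi$ is close to $h$ everywhere, and the distance is less than $\epsilon$ if $\mu$ was chosen small enough. $\Box$

\end{document}
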